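\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\imm}{\mathop{\rm imm}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\eps}{\varepsilon}
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\proved}{\nolinebreak\mbox{$\triangleright$}\medskip}
\newcommand{\remark}[1]{\medskip\noindent{\bf Remark #1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{predl}{Proposition}[section]
\newtheorem{sled}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Short Closed Geodesics\\ and Immersions of Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a simply connected closed Riemannian $n$-manifold with curvature
$1/4<K\le1$ has at least as many simple closed geodesics shorter than $4\pi$
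as the least dimension of a Euclidean space in which $\R P^n$ can be immersed.
This gives $2n-6\log_2n$ geodesics, whereas the classical bound of Alber and
Ballmann--Thorbergsson--Ziller can be as small as $(3n-1)/2$. The same estimate
holds for reversible Finsler metrics close to the round one. For these the
logarithmic correction cannot be removed: we construct such metrics with at most
$2n-\alpha(n)/8+4$ short closed geodesics, where $\alpha(n)$ is the binary digit
sum of $n$.
\end{abstract}

\begin{center}{\bf Introduction.}\end{center}

A manifold forces a certain number of critical points on a nondegenerate
function, and usually a much smaller number on an arbitrary one. For the
classical manifolds the first number is well understood. Dynnikov and
Veselov~\cite{dv} showed that on the classical groups and Grassmannians it is
attained by the height functions, whose gradient flows can be integrated
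explicitly. The second number is far less accessible.

The best known instance of this contrast concerns closed geodesics. The great
circles of the sphere $S^n$ form the Grassmannian $G=G_{n+1,2}(\R)$. A generic
height function on $G$ has $n(n+1)/2$ critical points, the coordinate planes,
and these correspond to the principal ellipses of an ellipsoid. When the round
metric is deformed with no assumption of nondegeneracy, how many of the great
circles must survive as closed geodesics?

For $n=2$ the answer is three, by the theorem of Lusternik and Schnirelmann. In
higher dimensions the method of subordinate homology classes, developed by
Alber~\cite{al}, leads to the number
$$g(n)=2n-s-1,\qquad n=2^k+s,\quad 0\le s<2^k,$$
which exceeds by one the mod~2 cup-length of $G$. Ballmann, Thorbergsson and
Ziller~\cite{btz} proved that a sphere with $1/4\le K\le1$ has at least $g(n)$
simple closed geodesics with lengths in $[2\pi,4\pi]$; see also
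Hingston~\cite{hi}. In the opposite direction, Ziller~\cite{zi} constructed
reversible Finsler metrics close to the round one with only $2n-1$ short closed
geodesics. The two numbers agree when $n$ is a power of two, but $g(n)$ drops to
$(3n-1)/2$ for $n=2^k-1$. To our knowledge neither has been improved since. The
recent preprint~\cite{oa} gives infinitely many closed geodesics on every
Riemannian sphere, which is a different matter: here the geodesics have to be
short and simple.

In this paper we close the gap up to a logarithmic term and show that such a
term is really present. Denote by $\imm(n)$ the least dimension of a Euclidean
space in which $\R P^n$ can be immersed. We prove that for $1/4<K\le1$ there are
at least
$$\imm(n)\ \ge\ 2n-6\log_2n$$
simple closed geodesics shorter than $4\pi$. The inequality displayed follows
from the nonimmersion theorem of Davis~\cite{da}. For $n=1000$, for example, one
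gets $1963$ geodesics instead of $g(1000)=1511$.

The idea is as follows. Ordinary cohomology cannot give more than $g(n)$, so we
use the Euler class in stable cohomotopy. The difficulty is that the homological
argument relies on knowing that the circles give nontrivial classes in the free
loop space, and this is not available in stable cohomotopy. We replace it by an
explicit map. Every loop on $S^n\subset\R^{n+1}$ bounds a harmonic disc, and
among the circles exactly the great ones bound a disc passing through the
origin. This is the content of the first section. In the second section we sweep
out a pinched sphere by short loops, which gives the result stated above.

In the third section we construct a function on $G$ with at most
$2n-\alpha(n)/8+4$ critical points. It defines a perturbation of the round
metric which commutes with the round geodesic flow and has exactly one short
closed geodesic for each critical point. Thus for reversible Finsler metrics the
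optimal number is $2n-\Theta(\log n)$ for almost all $n$.

Two things are left open. Our examples are not Riemannian, and the constants in
front of the logarithm in the two estimates do not match.

Throughout the paper $n\ge2$. Closed geodesics are nonconstant and are counted
without regard to parametrization or orientation.

\section{Harmonic discs and an Euler class on the Grassmannian.}

We begin with the space of parametrized circles. Let $\cal C$ consist of the
triples $x=(u,v,z)$, where $u,v\in\R^{n+1}$ are orthonormal, $z\perp u,v$ and
$|z|\le1$. To $x$ corresponds the loop
$$c_x(t)=z+\sqrt{1-|z|^2}\,(u\cos t+v\sin t)$$
on $S^n$. For $|z|=1$ it is a {\it point circle}. The group $O(2)$ acts freely
on $\cal C$ by changing the frame $(u,v)$, and on loops by changing the
parameter. If $\gamma$ is the tautological plane bundle over $G$, then
${\cal C}/O(2)$ is the disc bundle $D(\gamma^\perp)$.

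An orthogonal representation $V$ of $O(2)$ defines a vector bundle over $G$,
which we denote by the same letter. The standard representation gives $\gamma$,
and the determinant gives a line bundle $\det$ whose sphere bundle is the
oriented Grassmannian $G^+$. The {\it stable Euler class} $a(V)$ is the stable
fibrewise homotopy class of the inclusion $S^0\to S^V$. It is multiplicative
under direct sums, and its image in mod~2 cohomology is the top Stiefel--Whitney
class. We shall use the following standard fact~\cite[Part II, \S4]{cj}.

\medskip\noindent
(E) {\it A vector bundle $V$ of rank $N$ over a finite complex of dimension less
than $2N-2$ has a nowhere zero section if and only if $a(V)=0$.}
\medskip

Let $M$ be a closed manifold with a reversible Finsler metric, for instance a
Riemannian one, and let $\Lambda$ be the space of $H^1$-loops on $M$. We
normalize the energy $E$ so that it equals the square of the length for loops of
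constant speed. It is $O(2)$-invariant, has a locally Lipschitz gradient and
satisfies the Palais--Smale condition~\cite{kl,me}. Denote by $\varphi_s$ its
negative gradient flow and by $\ell$ the length of a shortest closed geodesic.

Call a continuous family of loops parametrized by $\cal C$ {\it admissible} if
it is $O(2)$-equivariant and the point circles give constant loops. A
{\it sweep of width $L$} is an admissible family $j:{\cal C}\to\Lambda$ with
$E\circ j\le L^2$ which has the following property. For some continuous map
$\kappa:M\to S^n$, the family $\kappa\circ j$ is homotopic to $x\mapsto c_x$
through admissible families of continuous loops.

Suppose that $M$ has a sweep $j$ of width $L<2\ell$, and that the closed
geodesics of length at most $L$ are finite in number and have $N$ different
lengths. Fix arbitrary nonzero representations $V_1,\dots,V_N$ of $O(2)$, and
put $V=V_1\oplus\dots\oplus V_N$.

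\begin{lemma}\label{ls}
For every $\eps>0$ there are a number $T\ge0$ and an equivariant map
$\psi:{\cal C}\to V$ such that $\psi(x)=0$ implies $E(\varphi_Tj(x))<\eps$.
\end{lemma}

\proof Let $e_1>\dots>e_N$ be the critical values of $E$ in $(0,L^2]$, and let
$K_i$ be the critical set at the level $e_i$. A closed geodesic shorter than
$2\ell$ is not an iterate, so no nontrivial rotation fixes it. No reflection
fixes it either, since its velocity does not vanish. Hence $K_i$ is a finite
union of free orbits and admits an equivariant map to $V_i\setminus0$. Extend
this map continuously to $\Lambda$ and average over $O(2)$. We get an
equivariant map $\psi_i:\Lambda\to V_i$, and $U_i=\{\psi_i\ne0\}$ is a
neighbourhood of $K_i$.

By the deformation lemma of Lusternik and Schnirelmann there is $\eps_i>0$ such
that the flow takes $\{E\le e_i+\eps_i\}\setminus U_i$ into
$\{E\le e_i-\eps_i\}$ in a fixed time. An interval of regular values is also
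crossed in a fixed time. Therefore there are times $s_1\le\dots\le s_N\le T$
such that every loop $\omega$ with $E(\omega)\le L^2$ satisfies either
$\varphi_{s_i}\omega\in U_i$ for some $i$, or $E(\varphi_T\omega)<\eps$. Put
$\psi=(\psi_1\varphi_{s_1}j,\dots,\psi_N\varphi_{s_N}j)$.~\proved

\begin{theorem}\label{euler}
Under the above assumptions $a(V)=0$.
\end{theorem}

\proof For a continuous loop $\omega$ on $S^n$ let $P_\omega:D^2\to\R^{n+1}$ be
its harmonic extension, given by the Poisson integral. The value $P_\omega(w)$
is continuous in $(\omega,w)$ and invariant under the diagonal action of $O(2)$.
It is different from zero if $|w|=1$, and also if $\omega$ lies in an open
hemisphere.

Consider the ball bundle
$${\cal B}=({\cal C}\times D^2)/O(2)=D(\gamma^\perp)\times_GD(\gamma).$$
Its fibres are balls in $\gamma^\perp\oplus\gamma=\R^{n+1}$. Every admissible
family $x\mapsto\omega_x$ of loops on $S^n$ gives a map
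$$\Psi:{\cal B}\to\R^{n+1},\qquad \Psi(x,w)=P_{\omega_x}(w),$$
with no zeros on $\partial{\cal B}$. Homotopic families give maps which are
homotopic with no zeros on $\partial{\cal B}$. The circles themselves bound flat
discs, so they give
$$(z,w)\longmapsto z+\sqrt{1-|z|^2}\,w,\qquad z\in\gamma^\perp,\quad w\in\gamma.$$
The linear homotopy from this map to $(z,w)\mapsto z+w$ has no zeros on
$\partial{\cal B}$.

Now choose $\eps$ so small that $\kappa$ takes every loop of energy less than
$\eps$ into an open hemisphere. Take $T$ and $\psi$ from Lemma~\ref{ls}, and let
$\Psi$ correspond to the family $\kappa\varphi_Tj$. The fibrewise map
$$(\Psi,\psi):{\cal B}\longrightarrow\R^{n+1}\oplus V$$
has no zeros at all, because $\psi(x)=0$ forces $\Psi(x,w)\ne0$ for all $w$. On
$\partial{\cal B}$ it is homotopic, through maps without zeros, first to
$(\Psi,0)$ and then to $(z+w,0)$. Hence the inclusion of sphere bundles
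$S(\R^{n+1})\to S(\R^{n+1}\oplus V)$ extends over the disc bundle. Its unreduced
fibrewise suspension $S^{n+1}\to S^{\R^{n+1}\oplus V}$ is therefore
null-homotopic, and this map represents $a(V)$.~\proved

\begin{sled}\label{count}
If $M$ has a sweep of width $L<2\ell$, then it has at least
$\max\{g(n),\imm(n)\}$ closed geodesics of length at most $L$. If there are only
finitely many, they have at least that many different lengths.
\end{sled}

\proof We may assume that there are finitely many, with $N$ different lengths.
For $2^k\le n<2^{k+1}$ the monomial $w_1^{2^{k+1}-2}w_2^{n-2^k}$ is nonzero in
$H^*(G;\Z_2)$, see~\cite{be}. It has $g(n)-1$ factors. Taking copies of $\det$
and $\gamma$ for the $V_i$ we get $N\ge g(n)$. In particular, $N\ge n+1$.

Now take $V_i=\det$ for all $i$. Since $\dim G=2n-2<2N-2$, by~(E) the bundle
$N\det$ has a nowhere zero section. This is the same as a map
$f:G^+\to S^{N-1}$ which is odd under the change of orientation. Put
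$$F(p,q)=\Big(|p\wedge q|\,f(p\wedge q),\ \langle p,q\rangle\Big)\in\R^{N+1},
\qquad p,q\in S^n,$$
the first component being zero for $p=\pm q$. This map is continuous, odd in
each variable and nowhere zero. So it defines an axial map
$\R P^n\times\R P^n\to\R P^N$. By the theorem of Adem, Gitler and
James~\cite{agj}, for $N>n$ such a map exists if and only if $\R P^n$ immerses
in $\R^N$.~\proved

The theorem of Davis~\cite{da} says that $\R P^{2(m+\alpha(m)-1)}$ does not
immerse in $\R^{4m-2\alpha(m)}$. Take $m=[n/2]-[\log_2n]+1$. Then
$\alpha(m)\le[\log_2n]$, so $2(m+\alpha(m)-1)\le n$, and
\begin{equation}\label{davis}
\imm(n)>4m-2\alpha(m)\ge 2n-6\log_2n.
\end{equation}
The example in the introduction corresponds to $m=494$, $\alpha(m)=7$.

\section{Short closed geodesics on pinched spheres.}

We now construct a narrow sweep of a pinched manifold. The corresponding bound
for the lengths of minimax geodesics is due to Ballmann, Thorbergsson and
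Ziller~\cite{btz}. Since we need the family of loops itself, we give a complete
argument.

It is convenient to change the scale. Let $M$ be a closed simply connected
Riemannian $n$-manifold with $1<K<4$. By Klingenberg's estimate its injectivity
radius is greater than $\pi/2$ (see~\cite{am}), and by Myers' theorem its
diameter is less than $\pi$. Fix $p\in M$. Let $B$ be the closed ball of radius
$\pi/2$ about $p$, and put $C=M\setminus{\rm int}\,B$.

\begin{lemma}\label{convex}
\begin{enumerate}
\item[\rm1)] A geodesic shorter than $\pi$ with ends in $C$ lies in $C$.
\item[\rm2)] A geodesic lying in $C$ has length at most $\pi$.
\item[\rm3)] There is a contraction $\Phi_s:C\to C$, $0\le s\le1$, of $C$ to a
point such that $\Phi_0={\rm id}$, every $\Phi_s$ is $1$-Lipschitz, and $\Phi$
is Lipschitz in $s$.
\end{enumerate}
\end{lemma}

\proof Put $\rho=-\cos d(p,\cdot)$, so that $C=\{\rho\ge0\}$. By Toponogov's
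theorem $\rho''\le-\rho$ in the barrier sense along unit speed geodesics.
Comparison with the sine gives 1). It also gives 2), unless $\rho$ vanishes
identically on the geodesic. This case is impossible, since $K>1$ makes the
Hessian of $d(p,\cdot)$ negative definite on the tangent spaces of $\partial B$.

For 3) we follow Sharafutdinov and use the gradient flow of the concave function
$\rho$ on $C$, see~\cite{pe}. It preserves $C$, has speed at most one and does
not increase distances. After unit time the image of $C$ lies in a convex set
$\{\rho\ge\rho_0\}$ with $\rho_0>0$. There $\rho''\le-\rho_0$, so distances
decrease exponentially. Once the image lies in a sufficiently small ball inside
$C$, we contract this ball radially, and then rescale the time.~\proved

Let $h$ be the last coordinate on $S^n$. The exponential maps identify the
northern hemisphere $\{h\ge0\}$ with $B$. By Rauch's theorem this identification
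$\iota$ does not increase lengths. Extend it to a map $f:S^n\to M$ by
$$f(y)=\Phi_{\min\{1,-2h(y)\}}\big(\iota(\bar y)\big),\qquad h(y)\le0,$$
where $\bar y$ is the projection of $y$ to the equator along the meridian. Note
that $f$ is constant on $\{h\le-1/2\}$ and takes the southern hemisphere into
$C$. If $\kappa:M\to S^n$ is the map collapsing $C$ to a point, then $\kappa f$
is homotopic to the identity. For a path $\omega$ in the zone $-1/2\le h\le0$,
item 3) of the lemma gives
\begin{equation}\label{length}
{\rm length}(f\omega)\le{\rm length}(\bar\omega)
+{\rm const}\cdot{\rm Var}(h\circ\omega).
\end{equation}

\begin{predl}\label{sweep}
For every $L>2\pi$ the manifold $M$ has a sweep of width $L$.
\end{predl}

\proof We deform the family $fc_x$ through admissible families. Fix a small
$\eta>0$. The height along a circle has the form
$$h(c_x(t))=z_0-A\cos(t-t_0),\qquad z_0=h(z),\quad A\ge0.$$
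The numbers $z_0$ and $A$ are $O(2)$-invariant. For $A>0$ the part of the circle
in the southern hemisphere, if nonempty, is an arc $J$ centred at $t_0$. When
the whole circle is southern, we regard it as an arc cut at the highest point.

{\it Step 1.} For $z_0>0$ the arc $J$ is less than half of the circle. Replace
its middle part, of relative size $\sigma(z_0)$, by the minimal great circle arc
with the same ends. Here $\sigma$ is continuous, equal to $0$ for
$z_0\le\eta^2/2$ and to $1$ for $z_0\ge\eta^2$. Denote the new loop by $c'_x$.
It has length at most $2\pi$, and the modified arc is still southern.

If $z_0\ge\eta^2$, then $c'_x$ lies in the northern hemisphere, so $fc'_x$ has
length at most $2\pi$. We claim that for $A\le\eta$ its length is at most
$2\pi+O(\eta)$.

Suppose first that the loop was not modified. At a point of the zone
$-1/2\le h\le0$ the projection to the equator has speed at most
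$\sqrt{(1-z_0^2)/(1-h^2)}=1+O(\eta)$, and the variation of $h$ is $4A$. So the
claim follows from~(\ref{length}).

Now suppose that the arc $|t-t_0|\le\theta$ was replaced. The midpoint of its
chord has height at least $-A\cos\theta$ and norm at least $\cos\theta$. Hence
the modified southern arc lies in $\{h\ge-A\}$, and the variation of $h$ on it
is at most $2A$. The projection increases its length by a factor $1+O(\eta)$ at
most, and~(\ref{length}) applies again.

{\it Step 2.} Consider the compact set of those $x$ for which $A\ge\eta/2$ and
$z_0\le2\eta^2$. On this set $J$ is a nondegenerate arc depending continuously
on $x$, and $fc'_x|_J$ is a path in $C$. Apply to these paths Birkhoff's
shortening process with fixed ends. That is, divide $J$ into a large even number
of equal parts, pass to the inscribed geodesic polygon, and then alternately
replace the odd and the even inner vertices by the midpoints of their
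neighbours. These operations are realized by homotopies which do not increase
length and commute with the reversal of $J$. By item 1) of Lemma~\ref{convex}
the paths remain in $C$.

A full step strictly decreases the energy of a polygon, unless the polygon is a
geodesic of constant speed. In that case its length is at most $\pi$, by
item 2). By compactness, after finitely many steps all our paths have length at
most $\pi+\eta$.

Run this homotopy up to a time given by a continuous function of $(A,z_0)$,
which is supported in the above compact set and prescribes the full time for
$A\ge\eta$, $z_0\le\eta^2$. For these values the northern arc has length at most
$\pi+2\arcsin\eta$, so the whole loop has length at most $2\pi+O(\eta)$. For all
other values this bound was obtained in Step 1, and Step 2 preserves it.

{\it Step 3.} It remains to pass from length to energy. Embed $M$ isometrically
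in a Euclidean space, convolve the loops with a narrow even kernel and project
back to $M$. We get a homotopic admissible family of smooth loops, continuous in
the $C^1$-topology, and the bound on the lengths grows arbitrarily little.

For each of these loops $\omega$ let $\chi$ be the diffeomorphism of the circle
with $\chi'$ proportional to $|\omega'|+\eta$ and $\int(\chi(t)-t)\,dt=0$. The
passage from $\omega$ to $\omega\chi^{-1}$ is equivariant and is equivariantly
homotopic to the identity. The new loops have speed at most $1+O(\eta)$. For
small $\eta$ they form the required sweep.~\proved

Returning to the usual normalization of curvature, we obtain the main result.

\begin{theorem}\label{main}
Let $M$ be a closed simply connected Riemannian $n$-manifold with sectional
curvature $1/4<K\le1$. Then $M$ has at least $\imm(n)$ simple closed geodesics
with lengths in $[2\pi,4\pi)$. In particular, there are more than
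$2n-6\log_2n$ of them.
\end{theorem}

\proof Choose $\delta$ with $1/4<\delta<\min K$. After multiplication of the
metric by $\delta$ Proposition~\ref{sweep} applies. Hence the original metric
has a sweep of any width greater than $2\pi/\sqrt\delta$, and so one of width
$L<4\pi$.

The injectivity radius is at least $\pi$, so every geodesic loop has length at
least $2\pi$. It follows that $L<2\ell$, and that a closed geodesic shorter than
$4\pi$ has no self-intersections. Now apply Corollary~\ref{count}
and~(\ref{davis}).~\proved

\remark1 Corollary~\ref{count} also recovers the bound $g(n)$. The new bound is
better whenever $n$ exceeds the preceding power of two by at least $6\log_2n$.

\section{Functions on the Grassmannian with few critical points and the
corresponding metrics.}

In this section we show that the estimate cannot be raised to $2n-{\rm const}$
for reversible Finsler metrics. The obstruction of the first section was the
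nonexistence of odd maps from $G^+$ to spheres, so we start by constructing such
maps. For nonsingular bilinear maps a saving of order $\alpha(n)$ was found by
Milgram~\cite{mi}. We need a skew-symmetric analogue, and obtain it by a
different method.

\begin{predl}\label{odd}
If $t\ge1$ and $\alpha(n)\ge4t+3$, then there is an odd map
$G^+\to S^{2n-2-t}$.
\end{predl}

\proof Put $N=2n-1-t$. By~(E) it suffices to prove that $a(\det)^N=0$. Let $R$
be the Postnikov section of the sphere spectrum which retains the stems
$\pi_i$ with $i<t$. It is a commutative ring spectrum. Since $N+t>\dim G$, the
groups $H^{N+i}(G;\pi_i)$, with any twisting, vanish for $i\ge t$. So it is
enough to prove that $a(\det)^N=0$ in twisted $R$-cohomology. Note that a product
of $t$ classes in $R^*(X)$ vanishes if each of them has zero image in
$H^*(X;\Z)$.

Put $Q=2^t$ and $D=4^t$. The obstruction to the $R$-orientability of a vector
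bundle is determined by its restriction to the $t$-skeleton, and $Q$ annihilates
$\widetilde{KO}(\R P^t)$. Hence the $Q$-fold multiple of the universal real line
bundle is $R$-orientable. Fix an orientation. For any line bundle $\mu$ over $X$
it turns $a(\mu)^Q$ into an untwisted class $\hat\mu\in R^Q(X)$, which reduces
to $w_1(\mu)^Q$ modulo~2. We need two properties of these classes.

First, $2^t\hat\mu=0$. Indeed, write the transfer of $1$ for the double covering
$S(\mu)$ as $2-u$. It annihilates $a(\mu)$, since $a(\mu)$ vanishes on $S(\mu)$.
The class $u$ has zero image in $H^0(X;\Z)$, so $2^ta(\mu)=u^ta(\mu)=0$.

Second, let $X$ be $G$ or $\R P^n\times\R P^n$. Suppose that $y,y'\in R^Q(X)$
are annihilated by $2^t$ and have the same reduction modulo~2. Then
\begin{equation}\label{witt}
y^D=(y')^D.
\end{equation}
Indeed, all torsion in $H^*(X;\Z)$ has order two, so $y-y'$ has zero integral
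image, and $(y-y')^t=0$. Moreover, $\binom Di$ is divisible by $2^t$ for
$0<i<t$. Now~(\ref{witt}) follows from the binomial formula.

Put $k=D\big([2n/QD]-2\big)$. This is a positive multiple of $D$ greater than
$2n/Q-3D$. Let $\lambda_1,\lambda_2$ be the tautological bundles over
$\R P^n\times\R P^n$ and $\lambda=\lambda_1\otimes\lambda_2$. By~(\ref{witt}),
$$\hat\lambda^k=(\hat\lambda_1+\hat\lambda_2)^k
=\sum_{i+j=k}\binom ki\hat\lambda_1^i\hat\lambda_2^j.$$
As $a(\lambda_1)^{n+1}=a(\lambda_2)^{n+1}=0$, only the terms with $i,j\le n/Q$
can be nonzero. For these terms $i,j>n/Q-3D$. Hence both $[i/4D]$ and $[j/4D]$
are equal to $n'$ or $n'-1$, where $n'=[n/4QD]$. So the binary expansions of $i$
and $j$ have at least
$$\alpha(n')-1\ge\alpha(n)-3t-3\ge t$$
common ones. By Kummer's theorem $\binom ki$ is divisible by $2^t$. Thus
$\hat\lambda^k=0$.

It remains to descend to the Grassmannian. The pairs of orthogonal lines form a
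submanifold $Y\subset\R P^n\times\R P^n$, which is a circle bundle
$\pi:Y\to G$. If we write $\mu=\det$, then $\pi^*\mu=\lambda|_Y$. Let $\tr$ be
the Becker--Gottlieb transfer of this bundle~\cite{bg}. The tangent bundle along
the fibres is $\lambda|_Y$. Therefore, with $x_i=w_1(\lambda_i)$, we have in
mod~2 cohomology
$$\pi^*\tr(x_1^Q)=(x_1+x_2)\,\frac{x_1^Q+x_2^Q}{x_1+x_2}=\pi^*w_1^Q.$$
Since $\pi^*$ is injective modulo~2, formula~(\ref{witt}) gives
$\hat\mu^D=(\tr\hat\lambda_1)^D$. On the other hand,
$$\tr(\hat\lambda_1)\,\hat\mu^k=\tr\big(\hat\lambda_1\hat\lambda^k\big)=0.$$
Hence $\hat\mu^{k+D}=0$. As $Q(k+D)\le2n-QD\le N$, this completes the
proof.~\proved

Next we convert the odd map into a function. The fusion of critical points used
below goes back to Takens~\cite{ta}. The estimate is modelled on Dranishnikov's
bound for the Lusternik--Schnirelmann category~\cite{dr}.

\begin{predl}\label{crit}
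Let $X$ be a closed connected manifold of dimension $d\ge7$. Suppose that there
is a map $\phi:X\to\R P^m$ which is injective on the fundamental group. Then $X$
has a smooth function with at most $(d+m)/2+5$ critical points.
\end{predl}

\proof Recall Takens' observation. Let a cobordism be obtained from a collar by
attaching one $d$-ball along a compact codimension zero submanifold $A$ of its
boundary sphere. Then it carries a function with at most one critical point,
constant and regular on each of the two ends. The local model is
$e^{-1/|x|^2}g(x/|x|)$, where $A=\{g\le0\}$ and $0$ is a regular value of $g$. So
it is enough to build $X$ by at most $(d+m)/2+5$ such attachments.

Choose a smooth triangulation of $X$ and a homotopic map $\phi$ which is
simplicial. For a simplex $\sigma$ put
$$a(\sigma)=\dim\phi(\sigma),\qquad b(\sigma)=\dim\sigma-a(\sigma).$$
Neither number increases on passing to a face. Divide the simplices into the
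following classes, in this order:
\begin{enumerate}
\item[1)] a maximal tree in the 1-skeleton;
\item[2)] the remaining edges;
\item[3)] the triangles;
\item[4)] the simplices with $3\le\dim\sigma\le d-3$, one class for each value
of $a(\sigma)+[b(\sigma)/2]$, in increasing order;
\item[5)] the $(d-2)$-simplices;
\item[6)] the $(d-1)$-simplices not crossed by a chosen maximal tree of the dual
graph;
\item[7)] all the remaining simplices.
\end{enumerate}
In 4) the value lies between $1$ and $(d+m-3)/2$, so there are at most
$(d+m)/2+5$ classes in all. Every initial union of classes is a subcomplex.

Consider the handle decomposition associated with the triangulation. For a given
class let $Z$ be the union of its handles, $W$ the union of the earlier handles,
and $A=Z\cap\partial W$. For the classes 1) and 7) the manifold $Z$ is a ball.
For the others we shall enlarge $A$ to $A'\subset\partial W$ by attaching
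handles of indices one and two, so that
$$Z'=Z\cup\big(A'\times[-1,0]\big)$$
is a ball. Here $\partial W\times[-1,0]$ is a collar in $W$. This suffices,
because $W\cup Z$ is diffeomorphic to the manifold obtained by removing the
collar from $W$ and attaching $Z'$ along $A'\times\{-1\}$.

For the classes 2), 3), 5) and 6) the manifold $Z$ is a disjoint union of balls
and $\partial W\setminus A$ is connected. So we only have to join the balls into
a tree by 1-handles.

Consider a class of type 4). Two incident simplices in it have the same image
under $\phi$, and their dimensions differ by one. Hence $Z$ is a regular
neighbourhood of a graph, and $\phi$ takes each component of this graph into one
simplex. Therefore all loops in $Z$ are contractible in $X$. The handles have
indices at least three, so the pair $(Z,A)$ is 2-connected.

Further, $W$ is a neighbourhood of a subcomplex of codimension at least three
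containing the 2-skeleton, and $A$ is a neighbourhood of a polyhedron of
codimension at least three in $\partial W$. It follows that
$\partial W\setminus{\rm int}\,A$ is connected and has the same fundamental
group as $X$, and that loops in $A$ can be pushed to $\partial A$.

Represent free generators of the fundamental groups of the components of $Z$ by
disjoint embedded circles in $\partial A$. By general position they bound
disjoint embedded discs in $\partial W\setminus{\rm int}\,A$. Add to $A$
neighbourhoods of these discs, and also 1-handles joining the components into a
tree. Then $Z'$ is contractible and has a 2-dimensional spine, so its boundary
is simply connected. By the $h$-cobordism theorem it is a ball.~\proved

\begin{sled}\label{function}
The Grassmannian $G$ has a smooth function with at most $2n-\alpha(n)/8+4$
critical points.
\end{sled}

\proof If $\alpha(n)<7$, use the general bound $\dim G+1=2n-1$ from~\cite{ta}.
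Otherwise put $t=[(\alpha(n)-3)/4]$, so that $t\ge(\alpha(n)-6)/4$. The odd map
of Proposition~\ref{odd} descends to a map $G\to\R P^{2n-2-t}$, which is an
isomorphism on $\pi_1=\Z_2$. Proposition~\ref{crit} gives a function with at
most $2n+3-t/2$ critical points.~\proved

The passage from functions to metrics is the construction of Katok and
Ziller~\cite{zi}. Given a smooth function $F$ on $G$, consider the Hamiltonian
$$H(q,p)=|p|\,\big(1+\eps F(q\wedge p)\big)$$
on $T^*S^n$ with the zero section removed. It is even and homogeneous of degree
one in $p$. For small $\eps>0$ its level $H=1$ is fibrewise strongly convex. So
it defines a reversible Finsler metric, which tends to the round one in the
$C^\infty$-topology as $\eps\to0$.

\begin{lemma}\label{katok}
For every $L>2\pi$ and all sufficiently small $\eps$, the prime closed geodesics
of this metric of length at most $L$ are exactly the great circles which are
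critical points of $F$.
\end{lemma}

\proof The function $|p|$ generates the periodic round geodesic flow and
Poisson commutes with $F(q\wedge p)$. Hence the flow of $H$ projects to the
Hamiltonian flow of $\eps F$ on the symplectic quotient $G^+$. The periods of
the nonconstant periodic orbits of a fixed smooth vector field on a closed
manifold are bounded away from zero~\cite{yo}. For $\eps F$ they are therefore
at least ${\rm const}/\eps$, which exceeds $L$ for small $\eps$. So a closed
geodesic of length at most $L$ lies over a critical point of $F$.

Over a critical point the vector field of $H$ is $1+\eps F$ times that of $|p|$.
Its orbit is the corresponding great circle, and its length is close to
$2\pi$.~\proved

Denote by $\beta(n)$ the largest integer such that all reversible Finsler
metrics in some $C^\infty$-neighbourhood of the round metric on $S^n$ have at
least $\beta(n)$ closed geodesics shorter than $3\pi$. Putting the results
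together, we arrive at the following estimate.

\begin{theorem}
For every $n\ge2$,
$$2n-6\log_2n<\imm(n)\le\beta(n)\le2n-\frac{\alpha(n)}8+4.$$
In particular, for all $n$ outside a set of density zero,
$$\frac1{17}\log_2n\le2n-\beta(n)\le6\log_2n.$$
\end{theorem}

\proof For a metric close to the round one $\ell>3\pi/2$, and the circles form a
sweep of width less than $3\pi$. The lower bounds follow from
Corollary~\ref{count} and~(\ref{davis}). The upper bound follows from
Corollary~\ref{function} and Lemma~\ref{katok}. Finally,
$\alpha(n)=(1/2+o(1))\log_2n$ outside a set of density zero.~\proved

\remark2 If $F$ is a generic height function from~\cite{dv}, then
Lemma~\ref{katok} gives the $n(n+1)/2$ coordinate circles, as on an ellipsoid.
By the theorem, degeneration can bring this number down to $2n-O(\log n)$ but no
further. It would be interesting to know whether Riemannian metrics can also
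have as few as $2n-c\,\alpha(n)$ short closed geodesics for some $c>0$.

\begin{thebibliography}{99}
\bibitem{am} U.~Abresch, W.~T.~Meyer, Injectivity radius estimates and sphere
theorems, in: Comparison Geometry, MSRI Publ. 30 (1997), 1--47.
\bibitem{agj} J.~Adem, S.~Gitler, I.~M.~James, On axial maps of a certain type,
Bol. Soc. Mat. Mexicana 17 (1972), 59--62.
\bibitem{al} S.~I.~Alber, On periodicity problems in the calculus of variations
in the large, Uspekhi Mat. Nauk 12:4 (1957), 57--124.
\bibitem{btz} W.~Ballmann, G.~Thorbergsson, W.~Ziller, Existence of closed
geodesics on positively curved manifolds, J. Differential Geom. 18 (1983),
221--252.
\bibitem{bg} J.~C.~Becker, D.~H.~Gottlieb, The transfer map and fiber bundles,
Topology 14 (1975), 1--12.
\bibitem{be} I.~Berstein, On the Lusternik--Schnirelmann category of
Grassmannians, Math. Proc. Cambridge Philos. Soc. 79 (1976), 129--134.
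\bibitem{cj} M.~C.~Crabb, I.~M.~James, Fibrewise Homotopy Theory, Springer,
1998.
\bibitem{da} D.~M.~Davis, A strong non-immersion theorem for real projective
spaces, Ann. of Math. 120 (1984), 517--528.
\bibitem{dr} A.~Dranishnikov, An upper bound on the LS category in presence of
the fundamental group, Algebr. Geom. Topol. 19 (2019), 3601--3614.
\bibitem{dv} I.~A.~Dynnikov, A.~P.~Veselov, Integrable gradient flows and Morse
theory, St.~Petersburg Math. J. 8 (1997), 429--446.
\bibitem{hi} N.~Hingston, Equivariant Morse theory and closed geodesics,
J. Differential Geom. 19 (1984), 85--116.
\bibitem{kl} W.~Klingenberg, Lectures on Closed Geodesics, Springer, 1978.
\bibitem{me} F.~Mercuri, The critical points theory for the closed geodesics
problem, Math. Z. 156 (1977), 231--245.
\bibitem{mi} R.~J.~Milgram, Immersing projective spaces, Ann. of Math. 85
(1967), 473--482.
\bibitem{oa} OpenAI, Infinitely many closed geodesic images on every Riemannian
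sphere, preprint, 2026.
\bibitem{pe} A.~Petrunin, Semiconcave functions in Alexandrov's geometry,
Surveys in Differential Geometry 11 (2007), 137--201.
\bibitem{ta} F.~Takens, The minimal number of critical points of a function on a
compact manifold and the Lusternik--Schnirelman category, Invent. Math. 6
(1968), 197--244.
\bibitem{yo} J.~A.~Yorke, Periods of periodic solutions and the Lipschitz
constant, Proc. Amer. Math. Soc. 22 (1969), 509--512.
\bibitem{zi} W.~Ziller, Geometry of the Katok examples, Ergodic Theory Dynam.
Systems 3 (1983), 135--157.
\end{thebibliography}
\end{document}
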